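\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Xb}{\mathbb{X}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\Tor}{\mathbb{T}^2}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Quad}{\mathrm{Quad}}
\newcommand{\Arm}{\mathrm{Arm}}
\newcommand{\Ring}{\mathrm{Ring}}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[RSW estimates without positive correlations]{Russo--Seymour--Welsh estimates for invariant random polynomials without positive correlations}
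\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove lower bounds on the probability that a quad is crossed by a nodal domain, or by the nodal set, of a Gaussian field whose correlations may change sign. The bounds hold on all relevant scales for orthogonally invariant random polynomials with essentially non-increasing spectral weights. This extends the theorem of Beliaev, Muirhead and Wigman on the Kostlan ensemble, and covers the real Fubini--Study ensemble, whose correlations oscillate and are not integrable.

For symmetric fields with correlations decaying like $d^{-2-\eta}$, we only need the covariance kernel to have non-zero integral. In the plane it follows that such fields do not percolate at the critical level. The main tool is an inequality $\P(A\cap B)\ge(\P(A)\P(B))^{q}$ for increasing events, which takes the place of the FKG inequality.
\end{abstract}
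\maketitle

\section{Introduction}

\subsection{Invariant ensembles of random polynomials}

Let $\{Y_{j,i}\}_{|i|\le j}$ be an $L^2$-orthonormal basis of real spherical harmonics of degree $j$ on the unit sphere $\Sph$. By Kostlan's classification \cite{Ko}, a centred Gaussian homogeneous polynomial of degree $n$ in three variables has an $O(3)$-invariant law exactly when its restriction to $\Sph$ can be written as
\begin{equation}\label{e:ens}
f(x)=\sum_{j\equiv n \ (\mathrm{mod}\ 2)}\sqrt{w_j}\sum_{|i|\le j}a_{j,i}Y_{j,i}(x).
\end{equation}
Here the $a_{j,i}$ are independent standard Gaussians, and the weights $w_j\ge0$ vanish for $j>n$. We always assume that some weight is non-zero. The \emph{nodal set} $\{f=0\}$ is the lift to the sphere of a random real algebraic curve in $\mathbb{RP}^2$.

Two choices of weights are canonical. The \emph{Kostlan ensemble} has covariance kernel $\langle x,y\rangle^n$, and the Legendre expansion of $t^n$ gives
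\begin{equation}\label{e:kos}
\frac{w_{j+2}}{w_j}=\frac{n-j}{n+j+3}.
\end{equation}
On the scale $n^{-1/2}$ its kernel converges to $e^{-|x-y|^2/2}$, which is positive and decays rapidly. The \emph{real Fubini--Study ensemble} is the standard Gaussian polynomial for the scalar product of $L^2(\Sph)$, so that $w_j=1$ for $j\le n$. On the scale $n^{-1}$ its normalised kernel converges to $2J_1(|x-y|)/|x-y|$, which changes sign infinitely often and decays only like $|x-y|^{-3/2}$.

We shall treat both ensembles as members of the following class.

\begin{definition}[Regular ensembles]\label{d:reg}
Let $M,N\ge1$. The ensemble \eqref{e:ens} is \emph{$(M,N)$-regular} if, for all $j,k\ge 0$ of the same parity as $n$,
\[ w_k\le Mw_j\qquad\text{whenever } j\le\max(k,N). \]
\end{definition}

In words, up to a factor $M$ the weights are constant until $N$ and non-increasing afterwards. The real Fubini--Study ensemble is $(1,n)$-regular. The Kostlan ensemble is $(e^2,\sqrt n)$-regular, since the ratio \eqref{e:kos} is less than one, and is at least $e^{-4/\sqrt n}$ when $j+2\le\sqrt n$.

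\subsection{RSW estimates under positive association}

Russo \cite{Ru} and Seymour and Welsh \cite{SW} showed that critical planar Bernoulli percolation crosses a rectangle of given shape with a probability that is bounded below independently of its size. Their proofs glue short crossings into long ones by means of the FKG inequality $\P(A\cap B)\ge\P(A)\P(B)$ for increasing events, and so does Tassion's proof for Voronoi percolation \cite{Ta}. By a theorem of Pitt \cite{Pi}, a Gaussian field satisfies the FKG inequality if and only if its covariance kernel is non-negative.

Beffara and Gayet \cite{BG1} proved RSW estimates for planar Gaussian fields with non-negative kernels that decay like a large power of the distance. The power was lowered in \cite{BM,RV,MV}, eventually to $2+\eta$. K\"ohler-Schindler and Tassion \cite{KT} then found a planar RSW theorem that uses only symmetry and the FKG inequality.

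On the sphere and the torus, RSW estimates are due to Beliaev, Muirhead and Wigman \cite{BMW}. Their principal result \cite[Theorem 1.5]{BMW} concerns the Kostlan ensemble on a fixed set whose closure contains no antipodal pair. It is derived from a general result \cite[Theorem 2.5]{BMW} on sequences of smooth symmetric fields that have a local limit on a scale $s_n\to0$. There the correlations must decay faster than $(d/s_n)^{-18-\eta}$, and their negative part must be $o(s_n^{12+\eta})$, so that the field can be replaced by one to which Pitt's theorem applies.

\subsection{Fields without positive association}

Much less is known if negative correlations survive in the local limit. Muirhead, Rivera and Vanneuville \cite{MRV} proved, for a very large class of planar fields, that the critical level for percolation is zero. Supercritical levels of spherical ensembles are studied by Muirhead and Wigman \cite{MW}. The method of \cite{MRV} requires a small change of level, and the boundedness of the nodal lines is left there as a conjecture.

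At the critical point, Beffara and Gayet \cite{BG2} obtained RSW estimates for lattice models close to a product measure, such as the antiferromagnetic Ising model at high temperature. They also report a bound of Vanneuville on rectangle crossings for Gaussian fields without positive association, which needs a rate of decay of correlations that depends on the shape of the rectangle. We know of no earlier RSW estimate that applies to the real Fubini--Study ensemble or to its local limit.

\subsection{Statement of the principal result: RSW estimates for regular ensembles}

We write $d$ for the geodesic distance and $B(x,r)$ for the closed ball.

\begin{definition}[Quads and crossing events]\label{d:quad}
A \emph{quad} $Q$ is a homeomorphic image of a closed square. Two opposite sides are called its \emph{ends}, and the other two its \emph{lateral sides}; exchanging these roles gives the dual quad $Q^*$. A set $\Sc$ \emph{crosses} $Q$ if a connected subset of $\Sc\cap Q$ meets both ends, and this event is denoted by $\Cc_Q(\Sc)$.

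For $\ell\ge1$ and $s>0$, let $\Quad_X(\ell,s)$ be the set of quads $Q\subseteq X$ whose ends are joined in $Q$ by a path $\Gamma$ that has diameter at most $\ell s$ and lies at distance at least $s$ from one of the lateral sides.
\end{definition}

For example, $\Quad_X(\ell,s)$ contains every quad in $X$ of diameter at most $\ell s$ whose lateral sides are at least $s$ apart. Let $\Arm_X(x,r,R)$ be the event that $X\cap\{f\ge0\}$ contains a continuum (a compact connected set) that meets both $B(x,r)$ and $\{y:d(x,y)\ge R\}$.

\begin{theorem}[RSW estimates for regular ensembles]\label{t:poly}
There is an absolute constant $C_0$ with the following property. Let $f$ be an $(M,N)$-regular ensemble of any degree, and let $X\subset\Sph$ be a non-empty closed set with $d(X,-X)\ge C_0/N$. Then there are positive constants $c=c(M,\ell)$, $C=C(M)$ and $\theta=\theta(M)$ such that:
\begin{enumerate}
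\item $\P(\Cc_Q(\{f>0\}))\ge c$ for all $s>0$ and $Q\in\Quad_X(\ell,s)$;
\item $\P(\Cc_Q(\{f=0\}))\ge c$ for all $s\ge C_0/N$ and $Q\in\Quad_X(\ell,s)$;
\item $\P(\Arm_X(x,r,R))\le C(r/R)^{\theta}$ for all $x\in\Sph$ and $R\ge r\ge C_0/N$.
\end{enumerate}
\end{theorem}

For the Kostlan ensemble this recovers the theorem of \cite{BMW}, with constants that do not depend on $X$, and with $X$ allowed to come within $C_0n^{-1/2}$ of its antipodal image. The main gain is in the class of ensembles. In particular, the nodal set of the real Fubini--Study ensemble satisfies RSW estimates down to its microscopic scale $1/n$, although this ensemble violates both the positivity and the decay hypotheses of \cite{BMW}.

\section{Outline of the paper}

We derive Theorem \ref{t:poly} from a criterion for general Gaussian fields, Theorem \ref{t:main}. That criterion rests on a statement about random sets, Theorem \ref{t:rsw}.

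\subsection{General RSW estimates for Gaussian fields}

Let $\Xb$ be the sphere $\Sph$, the flat torus $\Tor=\R^2/\mathbb Z^2$ or the plane $\R^2$, with a marked origin $0$. Quads and arm events on $\Xb$ are defined as above. The \emph{symmetries} of $\Sph$ are its isometries. Those of $\Tor$ and $\R^2$ are generated by the translations, the reflections in the axes and the quarter turn. A \emph{symmetric field} is an a.s.\ continuous centred Gaussian field $f$ on $\Xb$, with non-zero variance, whose law is invariant under the symmetries. We denote its covariance kernel by $\kappa$.

All measures on $\Xb$ below are finitely supported, unless stated otherwise. Let $\Mc(X)$ be the set of non-negative measures on $X$, and for a signed measure $\lambda$ put
\[ \sigma^2(\lambda)=\Var\Big(\int f\,d\lambda\Big)=\iint\kappa\,d\lambda\,d\lambda . \]

\begin{definition}[Weak positivity and separation]\label{d:pos}
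Let $\alpha\in(0,1]$. The field $f$, or the quadratic form $\sigma^2$, is \emph{$\alpha$-positive} on $X$ if
\begin{equation}\label{e:P}
\sigma^2(\mu+\nu)\ge\alpha\big(\sigma^2(\mu)+\sigma^2(\nu)\big)\qquad\text{for all }\mu,\nu\in\Mc(X).
\end{equation}
It is \emph{$(\alpha,s_0)$-separated} on $X$ if
\begin{equation}\label{e:S}
\alpha\sum_i\sigma^2(\mu_i)\le\sigma^2\Big(\sum_i\epsilon_i\mu_i\Big)\le\alpha^{-1}\sum_i\sigma^2(\mu_i)
\end{equation}
for all signs $\epsilon_i$ and all finite families $\mu_i\in\Mc(X)$ with supports at mutual distance at least $s_0$.
\end{definition}

Condition \eqref{e:P} says that two positive averages of $f$ never have correlation below $-(1-\alpha)$. For $\alpha=1$ it is the condition $\kappa\ge0$.

For compact $D$, let $\Gc^\pm(D,s)$ be the event that every connected subset of $D\cap\{\pm f\le0\}$ has diameter less than $s$. On $\Gc^+(D,s)$, the set $\{f>0\}$ crosses every quad in $D$ whose lateral sides are at least $s$ apart.

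\begin{theorem}[RSW estimates for general Gaussian fields]\label{t:main}
Let $f$ be a symmetric field that is $\alpha$-positive on a closed set $X\subseteq\Xb$ and on some ball of radius $\delta_0$, where $\delta_0=\infty$ if $\Xb=\R^2$. For each $\ell\ge1$ there is a $c=c(\alpha,\delta_0,\ell)>0$ such that the following holds for all $s>0$, all compact $D,D'\subseteq X$ of diameter at most $\ell s$, and all $Q\in\Quad_X(\ell,s)$:
\begin{enumerate}
\item $\P(\Gc^+(D,s))\ge c$ and $\P(\Cc_Q(\{f>0\}))\ge c$.
\end{enumerate}
If $f$ is also $(\alpha,s_0)$-separated on $X$, then:
\begin{enumerate}
\setcounter{enumi}{1}
\item $\P(\Gc^+(D,s)\cap\Gc^-(D',s))\ge c$ if $d(D,D')\ge s_0$, and $\P(\Cc_Q(\{f=0\}))\ge c$ if $s\ge3s_0$;
\item $\P(\Arm_X(x,r,R))\le C(r/R)^\theta$ for $R\ge r\ge s_0$, where $C,\theta>0$ depend only on $\alpha$ and $\delta_0$.
\end{enumerate}
\end{theorem}

No smoothness or local limit is assumed. The estimates of \cite{BMW} are phrased in terms of chains of boxes. They follow on taking $D$ and $D'$ to be the unions of the boxes in such chains, since $\Gc^{\pm}$ at a small enough scale forces a crossing of every box.

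When correlations decay quickly, the hypotheses are easy to check.

\begin{theorem}[Short-range fields]\label{t:short}
There is an absolute constant $c_0>0$ with the following property. Let $M\ge1$, $\eta>0$ and $r\in(0,1]$, and let $f$ be a symmetric field with
\begin{equation}\label{e:decay}
|\kappa(x,y)|\le M\big(1+d(x,y)/r\big)^{-2-\eta}\qquad\text{for }x,y\in X.
\end{equation}
Assume one of the following:
\begin{enumerate}
\item[(a)] $X=\Xb$ and $\int_\Xb\kappa(0,y)\,dy\ge r^2/M$;
\item[(b)] $\Xb$ is compact, $\kappa(x,y)\ge1/M$ when $d(x,y)\le r$, and $\kappa\ge-c_0r^2/M$ on $X\times X$.
\end{enumerate}
Then $f$ is $\alpha$-positive and $(\alpha,vr)$-separated on $X$, with $\alpha$ and $v$ depending only on $M$ and $\eta$. Hence Theorem \ref{t:main} applies if $X$ is closed and contains a ball of radius $\delta_0$.
\end{theorem}

For large $n$, the hypotheses of \cite[Theorem 2.5]{BMW} imply \eqref{e:decay} and (b), with $r$ a small multiple of $s_n$. Case (b) therefore contains that theorem, and replaces its exponents $18+\eta$ and $12+\eta$ by $2+\eta$ and $2$. Case (a) has no pointwise sign condition at all.

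\begin{corollary}[No percolation at the critical level]\label{c:plane}
Let $f$ be a symmetric field on $\R^2$, and assume one of the following:
\begin{enumerate}
\item[(a)] $\kappa(0,x)=O(|x|^{-2-\eta})$ for some $\eta>0$, and $\int\kappa(0,x)\,dx\ne0$;
\item[(b)] $f$ has a spectral density $\rho$, and for some $M$ we have $\rho(\xi')\le M\rho(\xi)$ whenever $|\xi|\le|\xi'|$.
\end{enumerate}
Then part (1) of Theorem \ref{t:main} holds with $X=\R^2$, and a.s.\ all components of $\{f\ge0\}$ and of $\{f\le0\}$ are bounded. In case (a), and in case (b) with $\rho$ bounded, parts (2) and (3) hold too, for some $s_0$.
\end{corollary}

This proves the conjecture of \cite{MRV} for these fields. It does not prove it in full: the random plane wave and the random spherical harmonics, which have no low frequencies, are not covered. The condition on the integral in (a) is also a real limit of the method. Suppose that the integral vanishes, take $\xi$ with $\rho(\xi)>0$ and a bump function $\chi\ge0$, and consider the measures $\chi(x/R)(1\pm\cos\langle\xi,x\rangle)\,dx$. Each has variance of order $R^2$ while their sum has variance $o(R^2)$, so after discretisation they violate \eqref{e:P}.

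\subsection{Overview of the proof of Theorem \ref{t:poly}}

There are three steps.
\begin{enumerate}
\item We show that $\alpha$-positivity implies the \emph{weak FKG inequality}
\begin{equation}\label{e:wfkg}
\P(A\cap B)\ge\big(\P(A)\P(B)\big)^{1/\alpha}
\end{equation}
for increasing events. In the same way, \eqref{e:S} gives a multiplicative substitute for the asymptotic independence used in \cite{BG1,BMW}.
\item We show that \eqref{e:wfkg}, symmetry and self-duality imply RSW estimates.
\item We check \eqref{e:P} and \eqref{e:S}. For a spectrum that is constant up to frequency $L$, the variance $\sigma^2(\mu)$ of a \emph{non-negative} measure is comparable to a multiple of $(\mu\otimes\mu)\{d\le1/L\}$, in spite of the oscillations of the kernel. A regular ensemble is comparable to a mixture of such spectra.
\end{enumerate}

The first step belongs to the circle of ideas around Borell's reverse hypercontractivity \cite{Bo}. Chen, Dafnis and Paouris \cite{CDP} proved inequalities of the same form for arbitrary events, under a variance hypothesis on all \emph{signed} measures. That hypothesis fails for overlapping sets, and for analytic fields it fails even for distant ones, since their maximal correlation equals one (see \cite{Mu}). Our observation is that monotone events require it only for non-negative measures, and that in this form it holds for many fields. The proof uses the martingale approach to hypercontractivity, which goes back to Neveu \cite{Ne}.

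The second step follows the cascading argument of K\"ohler-Schindler and Tassion \cite{KT}. Their theorem is planar and assumes the full FKG inequality, so we give a complete proof of the version that we need.

\subsection{RSW estimates for abstract random sets}

Let $\Sc$ be a random open subset of $\Xb$. A \emph{connection event} in a compact set $D$ is the event that $\Sc$ contains at least one member of a given family of compact subsets of $D$. We assume that such events are measurable. They are closed under finite intersections. They include crossing events, since an open set that crosses a quad does so by a path.

\begin{theorem}[RSW estimates for abstract random sets]\label{t:rsw}
There is an $s_1\in(0,\infty]$, depending only on $\Xb$ and infinite for $\Xb=\R^2$, with the following property. Let $0<s<s_1$ and $\alpha\in(0,1]$, and suppose that $\Sc$ satisfies:
\begin{enumerate}
\item Symmetry: its law is invariant under the symmetries of $\Xb$.
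\item Non-degeneracy: $\P(0\in\Sc)\ge1/2$.
\item Self-duality: $\P(\Cc_Q(\Sc))+\P(\Cc_{Q^*}(\Sc))=1$ for all quads $Q\subseteq B(0,100s)$.
\item Weak FKG: \eqref{e:wfkg} holds for all connection events $A,B$ in $B(0,100s)$.
\end{enumerate}
Then, with probability at least $c(\alpha)>0$, the set $\Sc$ contains a circuit in $B(0,40s)$ that surrounds $B(0,s/2)$.
\end{theorem}

\subsection{Summary of the remaining sections}

Section \ref{s:proof} states the Gaussian inequality and the variance estimates, and combines them with Theorem \ref{t:rsw} to prove all the other results above. Theorem \ref{t:rsw} is proved in section \ref{s:rsw}. The Gaussian inequality and the variance estimates are proved in section \ref{s:aux}.

\section{Proof of Theorem \ref{t:poly}: RSW estimates for regular ensembles}\label{s:proof}

We use two standard facts from topology.
\begin{itemize}
\item[(T1)] If $F$ is a closed subset of a quad $Q$, then either $F$ crosses $Q^*$ or $Q\setminus F$ contains a path joining the ends of $Q$, but not both.
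\item[(T2)] If a continuous function $\varphi$ takes values $a<b$ on a continuum $K$, then it takes both values on some component of $K\cap\{a\le\varphi\le b\}$.
\end{itemize}

\subsection{Correlation inequalities}

We regard an event that depends on $f|_D$, for $D$ compact, as a subset of $C(D)$ with the uniform norm. Connection events of $\{f>0\}$ are open and increasing. So is $\Gc^+(D,s)$, because continua in $D$ form a compact set in the Hausdorff metric.

\begin{proposition}[H\"older-type inequalities for monotone events]\label{p:holder}
Let $f$ be a continuous centred Gaussian field, and let $q>0$. For $1\le i\le k$, let $D_i$ be compact, let $\epsilon_i=\pm1$, and let $A_i\subseteq C(D_i)$ be an open or closed event that is increasing if $\epsilon_i=1$ and decreasing if $\epsilon_i=-1$. If
\begin{equation}\label{e:cone}
q\,\sigma^2\Big(\sum_i\epsilon_i\mu_i\Big)\ge\sum_i\sigma^2(\mu_i)\qquad\text{for all }\mu_i\in\Mc(D_i),
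\end{equation}
then $\P(\bigcap_iA_i)\ge\prod_i\P(A_i)^q$. If instead the reverse of \eqref{e:cone} holds for all $\mu_i\in\Mc(D_i)$, then $\P(\bigcap_iA_i)\le\prod_i\P(A_i)^q$.
\end{proposition}

Taking $k=2$ and $q=1/\alpha$ shows that $\alpha$-positivity implies \eqref{e:wfkg}. It also gives self-duality without any smoothness, through a shift argument like the one used for thresholds in \cite{Mu}.

\begin{lemma}[Self-duality]\label{l:dual}
If a symmetric field $f$ is $\alpha$-positive on a quad $Q$, then
\[ \P(\Cc_Q(\{f>0\}))+\P(\Cc_{Q^*}(\{f>0\}))=1 . \]
\end{lemma}

\begin{proof}
By (T1), and since $-f$ has the same law as $f$,
\[ 1-\P(\Cc_Q(\{f>0\}))=\P(\Cc_{Q^*}(\{f\ge0\})). \]
It remains to replace $\{f\ge0\}$ by $\{f>0\}$ on the right.

Cover $Q$ by finitely many sets, say $m$, on each of which $\kappa\ge\kappa(0,0)/2$. A probability measure $\mu\in\Mc(Q)$ gives mass at least $1/m$ to one of them, so \eqref{e:P} gives $\sigma^2(\mu)\ge\alpha\kappa(0,0)/(2m^2)$. Hence the element $\zeta$ of least norm in the closed convex hull of $\{f(x):x\in Q\}$ in $L^2(\P)$ is non-zero. It satisfies $\E[\zeta f(x)]\ge\E[\zeta^2]$ for all $x\in Q$.

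Thus $f=g+\zeta h$, where $h=\E[\zeta f]/\E[\zeta^2]\ge1$ on $Q$ and $g$ is independent of $\zeta$. If $\{g+uh\ge0\}$ crosses $Q^*$, then so does $\{g+u'h>0\}$ for every $u'>u$. Given $g$, the two crossing events therefore differ for at most one value of $\zeta$, and this value has probability zero.
\end{proof}

\subsection{Proof of Theorem \ref{t:main} assuming Theorem \ref{t:rsw} and Proposition \ref{p:holder}}

By Proposition \ref{p:holder} and Lemma \ref{l:dual}, Theorem \ref{t:rsw} applies to $\Sc=\{f>0\}$ on all scales up to $s_*=\min(s_1/2,\delta_0/100)$. By symmetry, for every $x\in\Xb$ and every finite $t\le s_*$,
\begin{equation}\label{e:circ}
\P\big(\{f>0\}\text{ contains a circuit in }B(x,40t)\text{ around }B(x,t/2)\big)\ge c(\alpha).
\end{equation}

\emph{The events $\Gc^\pm$.} Put $t=\min(s/100,s_*)$ and cover $D$ by balls $B(x_i,t/2)$. The number of balls needed is bounded in terms of $\ell$ and $\delta_0$, since either $s_*=\infty$ or $\Xb$ has diameter at most $\pi$. Let $A_i$ be the event that no connected subset of $D\cap\{f\le0\}$ meets both $B(x_i,t/2)$ and $\{d(x_i,\cdot)\ge41t\}$. This is an open increasing event in $C(D)$, and $\P(A_i)\ge c(\alpha)$ by \eqref{e:circ}. Since $82t<s$ we have $\bigcap_iA_i\subseteq\Gc^+(D,s)$. Repeated use of \eqref{e:wfkg} on $D$, together with the sign symmetry, now gives
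\begin{equation}\label{e:G}
\P(\Gc^-(D,s))=\P(\Gc^+(D,s))\ge c_1(\ell)>0,
\end{equation}
where $c_1(\ell)$ also depends on $\alpha$ and $\delta_0$. If $f$ is $(\alpha,s_0)$-separated and $d(D,D')\ge s_0$, then Proposition \ref{p:holder} applies with signs $(1,-1)$ and $q=1/\alpha$. It gives
\begin{equation}\label{e:GG}
\P(\Gc^+(D,s)\cap\Gc^-(D',s))\ge c_1(\ell)^{2/\alpha}.
\end{equation}

\emph{Crossings of quads.} Let $Q\in\Quad_X(\ell,s)$, let $\Gamma$ be as in Definition \ref{d:quad}, and set
\[ \varphi=d(\cdot,\Gamma),\qquad D=Q\cap\{\varphi\le s/3\},\qquad D'=Q\cap\{2s/3\le\varphi\le s\}. \]
These sets have diameter at most $(\ell+2)s$, and $d(D,D')\ge s/3$. A continuum in $Q$ that joins the lateral sides meets $\Gamma$, by (T1), and it also meets $\{\varphi\ge s\}$. By (T2) it contains connected subsets of $D$ and of $D'$ of diameter at least $s/3$.

On $\Gc^+(D,s/3)$ no such continuum lies in $\{f\le0\}$, so $\{f>0\}$ crosses $Q$ by (T1). If $\Gc^-(D',s/3)$ occurs as well, then $f$ takes both signs on every path in $Q$ joining the lateral sides, so $\{f=0\}$ crosses $Q$ by (T1) applied to $Q^*$. Parts (1) and (2) now follow from \eqref{e:G} and \eqref{e:GG}, used also with $(3\ell+6,s/3)$ in place of $(\ell,s)$.

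\emph{Arm events.} Let $k=\lfloor\log_4(R/r)\rfloor$, and for $0\le j<k$ let
\[ D_j=X\cap\{4^jr\le d(x,\cdot)\le2\cdot4^jr\}. \]
These sets are at mutual distance at least $s_0$. By (T2), on $\Arm_X(x,r,R)$ none of the events $\Gc^-(D_j,4^jr)$ occurs. Their complements are closed and increasing, and have probability at most $1-c_1(4)$. By the upper bound in \eqref{e:S}, the second part of Proposition \ref{p:holder} applies with $q=\alpha$. Hence $\P(\Arm_X(x,r,R))\le(1-c_1(4))^{\alpha k}$, which proves part (3). \qed

\subsection{Variance estimates}

For a signed measure $\lambda$ and $r>0$, define
\[ I_r(\lambda)=(|\lambda|\otimes|\lambda|)\{(x,y):d(x,y)\le r\}. \]
Call $\lambda$ \emph{$u$-split} if the supports of its positive and negative parts are at distance at least $u$. A non-negative measure is $u$-split for every $u$.

\begin{lemma}[Sufficient conditions for positivity and separation]\label{l:stab}
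\leavevmode
\begin{enumerate}
\item Let $u>r$ and $a>0$. Suppose that $aI_r(\lambda)\le\sigma^2(\lambda)\le\alpha^{-1}aI_r(\lambda)$ for every $u$-split $\lambda$ on $X$. Then $\sigma^2$ is $\alpha$-positive and $(\alpha,u)$-separated on $X$.
\item Both properties are preserved, with the same constants, when a family of forms is integrated against a non-negative measure.
\item If $\sigma^2\le\sigma_*^2\le M\sigma^2$, then each property passes from $\sigma_*^2$ to $\sigma^2$, with $\alpha$ replaced by $\alpha/M$.
\end{enumerate}
\end{lemma}

\begin{proof}
For non-negative measures, $I_r(\mu+\nu)\ge I_r(\mu)+I_r(\nu)$. If the supports of the $\mu_i$ are at mutual distance at least $u$, then $\sum\epsilon_i\mu_i$ is $u$-split and $I_r(\sum\epsilon_i\mu_i)=\sum I_r(\mu_i)$. This gives (1). The other claims hold because \eqref{e:P} and \eqref{e:S} are linear in $\sigma^2$.
\end{proof}

The next two estimates are proved in section \ref{s:aux}. For a symmetric kernel $K$, not necessarily positive-definite, write $K[\lambda]=\iint K\,d\lambda\,d\lambda$.

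\begin{lemma}[Integrable kernels]\label{l:ker}
\leavevmode
\begin{enumerate}
\item If $\Xb$ is compact and $r\le1$, then $\mu(\Xb)^2\le Cr^{-2}I_r(\mu)$ for $\mu\in\Mc(\Xb)$, with $C$ absolute.
\item If $|K|\le M(1+d/r)^{-2-\eta}$ on $X\times X$, then $K[\lambda]\le C_\eta MI_r(\lambda)$ for all $\lambda$ on $X$.
\item Suppose in addition that $K[\mu]\ge bI_r(\mu)$ for all $\mu\in\Mc(X)$, where $b>0$. Then there is a $v=v(M,\eta,b)\ge2$ such that $K[\lambda]\ge\frac b2I_r(\lambda)$ for all $vr$-split $\lambda$ on $X$.
\end{enumerate}
\end{lemma}

Let $E_L(\lambda)$ be the energy of $\lambda$ at frequencies up to $L$. On $\Sph$, $\Tor$ and $\R^2$ respectively, this is
\[ \sum_{j\le L}\sum_{|i|\le j}\Big(\int Y_{j,i}\,d\lambda\Big)^2,\qquad
\sum_{\xi\in2\pi\mathbb Z^2,\ |\xi|\le L}|\hat\lambda(\xi)|^2,\qquad
\int_{|\xi|\le L}|\hat\lambda(\xi)|^2\,d\xi, \]
where $\hat\lambda(\xi)=\int e^{-\mathrm i\langle\xi,x\rangle}d\lambda(x)$.

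\begin{proposition}[Constant spectrum]\label{p:band}
There are absolute constants $c,C>0$ and $C_1\ge2$ such that, for all $L\ge1$ (all $L>0$ if $\Xb=\R^2$) and all $(C_1/L)$-split $\lambda$,
\[ cL^2I_{1/L}(\lambda)\le E_L(\lambda)\le CL^2I_{1/L}(\lambda). \]
\end{proposition}

\subsection{Proofs of Theorem \ref{t:poly}, Theorem \ref{t:short} and Corollary \ref{c:plane}}

\begin{proof}[Proof of Theorem \ref{t:poly}]
Define $w^*(u)=\max_kw_k$ for $0\le u\le N$, and $w^*(u)=\max_{k\ge u}w_k$ for $u>N$. By regularity, $w_j\le w^*(j)\le Mw_j$ for all $j\equiv n\pmod2$. The function $w^*$ is non-increasing, left-continuous, constant on $[0,N]$ and eventually zero. Hence $w^*(u)=\tau([u,\infty))$ for a finite measure $\tau$ on $[N,\infty)$.

Let $\check\lambda$ be the antipodal image of $\lambda$. Since $Y_{j,i}(-x)=(-1)^jY_{j,i}(x)$, the form
\[ F_L(\lambda)=\tfrac14E_L\big(\lambda+(-1)^n\check\lambda\big) \]
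consists of the terms of $E_L(\lambda)$ with $j\equiv n\pmod2$. Therefore
\begin{equation}\label{e:mix}
\sigma^2(\lambda)\le\int F_L(\lambda)\,\tau(dL)\le M\sigma^2(\lambda).
\end{equation}

Let $X'$ be any set with $d(X',-X')\ge C_1/N$, and let $L\ge N$. If $\lambda$ is a $(C_1/L)$-split measure on $X'$, then $\lambda\pm\check\lambda$ is also $(C_1/L)$-split, and $I_{1/L}(\lambda\pm\check\lambda)=2I_{1/L}(\lambda)$. By Proposition \ref{p:band} and Lemma \ref{l:stab}(1), the form $F_L$ is $\alpha_0$-positive and $(\alpha_0,C_1/N)$-separated on $X'$, with $\alpha_0$ absolute. By \eqref{e:mix} and the rest of Lemma \ref{l:stab}, the same is true of $f$ with $\alpha=\alpha_0/M$.

Set $C_0=3C_1$. We may take $X'=X$. Since $C_0/N\le d(X,-X)\le\pi$, we have $C_1/N\le\pi/3<\pi-1$, so we may also take $X'$ to be a ball of radius $1/2$. Now apply Theorem \ref{t:main} with $\delta_0=1/2$ and $s_0=C_1/N$.
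\end{proof}

\begin{proof}[Proof of Theorem \ref{t:short}]
By Lemma \ref{l:ker} and Lemma \ref{l:stab}(1), it is enough to find $b=b(M,\eta)>0$ such that $\sigma^2(\mu)\ge bI_r(\mu)$ for all $\mu\in\Mc(X)$.

In case (b), Lemma \ref{l:ker}(1) shows that, for $c_0$ small enough,
\[ \sigma^2(\mu)\ge M^{-1}\big(I_r(\mu)-c_0r^2\mu(\Xb)^2\big)\ge I_r(\mu)/(2M). \]

In case (a), the kernel $\kappa$ acts at each frequency as multiplication by the non-negative number $\int\kappa(0,y)e(y)\,dy$. Here $e(y)=P_j(\cos d(0,y))$ on the sphere, with $P_j$ the Legendre polynomial, and $e(y)=\cos\langle\xi,y\rangle$ in the flat cases. Let $L=\varepsilon/r$ with $\varepsilon\in(0,1)$. At frequencies up to $L$ we have $|1-e(y)|\le\min(2,L^2d(0,y)^2)$; on the sphere this follows from $|P_j'|\le j(j+1)/2$. By \eqref{e:decay}, the multipliers at these frequencies differ from $\int\kappa(0,y)\,dy$ by at most
\[ 2\pi Mr^2\int_0^\infty(1+u)^{-2-\eta}\min(2,\varepsilon^2u^2)\,u\,du . \]
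Choose $\varepsilon=\varepsilon(M,\eta)$ so that this is at most $r^2/(2M)$. These multipliers are then at least $r^2/(2M)$, and Proposition \ref{p:band} gives
\[ \sigma^2(\mu)\ge cM^{-1}r^2E_L(\mu)\ge c'M^{-1}\varepsilon^2I_{1/L}(\mu)\ge c'M^{-1}\varepsilon^2I_r(\mu). \]
If $\Xb$ is compact and $L<1$, the middle inequality follows instead from $E_L(\mu)\ge\mu(\Xb)^2/(4\pi)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:plane}]
In case (a) the integral is positive, being a positive multiple of the spectral density at the origin. So Theorem \ref{t:short}(a) applies with $r=1$.

In case (b), put $\rho^*(u)=\sup_{|\xi|\ge u}\rho(\xi)$ for $u>0$, so that $\rho(\xi)\le\rho^*(|\xi|)\le M\rho(\xi)$. This function is non-increasing, and it is finite and tends to zero because $\rho$ is integrable. Hence $\rho^*(u)=\tau([u,\infty))$ for almost every $u$, for some measure $\tau$ on $(0,\infty)$, and \eqref{e:mix} holds with $E_L$ in place of $F_L$. Proposition \ref{p:band} and Lemma \ref{l:stab} show that $f$ is $\alpha$-positive for some $\alpha>0$. If $\rho$ is bounded, take $N=|\xi_0|>0$ with $\rho(\xi_0)>0$. Then $\rho$ is bounded below on $B(0,N)$, so after increasing $M$ we may redefine $\rho^*$ to equal $\sup\rho$ on $(0,N]$. Now $\tau$ is carried by $[N,\infty)$, and $f$ is also $(\alpha,C_1/N)$-separated for some $\alpha>0$.

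Thus Theorem \ref{t:main} applies as claimed. By \eqref{e:circ}, with probability at least $c(\alpha)$ there are positive circuits around $B(0,t/2)$ for infinitely many integers $t$, and then every bounded set is surrounded by a positive circuit. The latter event is translation invariant, and $f$ is ergodic because its spectral measure has no atoms. So the event has probability one, and all components of $\{f\le0\}$ are bounded. The same holds for $-f$.
\end{proof}

\section{Proof of Theorem \ref{t:rsw}: RSW estimates for random sets}\label{s:rsw}

Throughout this section $\Sc$ satisfies the hypotheses of Theorem \ref{t:rsw}, and $t\le s$. All events that we intersect are connection events in $B(0,100s)$. By \eqref{e:wfkg}, if $k$ such events each have probability at least $q>0$, then their intersection has probability bounded below in terms of $k$, $q$ and $\alpha$.

\subsection{Coordinates and approximate symmetries}

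We use Cartesian coordinates $(x,y)$ near the origin in the flat cases. On the sphere we put the origin on the equator, and let $x$ and $y$ be longitude and latitude. A \emph{rectangle} is a product of intervals in these coordinates. In all cases, the maps $(x,y)\mapsto(\pm x+a,y)$ are symmetries. For $u$ in the range of scales that we use, $B(0,u)\subseteq[-u,u]^2\subseteq B(0,\sqrt2u)$.

Let $\vartheta(x,y)=(-y,x)$. For $z\in\R^2$ and $j\in\{0,1\}$ we define a symmetry $g_{z,j}$ as follows. In the flat cases, $g_{z,j}(w)=z+\vartheta^jw$. On the sphere, we make $j$ quarter turns about the origin, rotate by $z_2$ along the meridian of the origin, and then rotate by $z_1$ about the poles. The map $(z,w)\mapsto g_{z,j}(w)$ is smooth, and its differential at $(0,0)$ is $(z,w)\mapsto z+\vartheta^jw$. So in the compact cases we can fix $s_1$ small enough that the coordinates are valid on $[-200s_1,200s_1]^2$, and that
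\begin{equation}\label{e:approx}
|g_{z,j}(w)-(z+\vartheta^jw)|\le t/1000\qquad\text{for }z,w\in[-50t,50t]^2,\quad t<s_1.
\end{equation}
Note that $g_{0,1}$ preserves every ball centred at the origin.

\begin{lemma}[Moving rectangles]\label{l:move}
\leavevmode
\begin{enumerate}
\item Let $R\subseteq[-50t,50t]^2$ be a rectangle with a chosen pair of opposite sides as ends, and let $z\in[-50t,50t]^2$. Obtain $R'$ from $z+\vartheta^jR$ by moving each end inwards, and each lateral side outwards, by at least $t/1000$. Then $\P(\Cc_{R'}(\Sc))\ge\P(\Cc_R(\Sc))$.
\item A rectangle in $[-50t,50t]^2$ of height $h\le10t$ and width at least $h+t/20$ is crossed vertically with probability at least $1/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{e:approx}, the image under $g_{z,j}$ of a path crossing $R$ contains a path crossing $R'$, which gives (1). By self-duality, the centred square of side $h+t/40$ is crossed in one of the two directions with probability at least $1/2$. Applying (1) to this square gives (2).
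\end{proof}

\subsection{From bridges to circuits}

A rectangle $R=[x_0-a,x_0+a]\times[y_1,y_2]$ is \emph{$t$-admissible} if
\[ |x_0|\le t,\qquad-5t\le y_1<y_2\le5t,\qquad y_2-y_1+t/10\le2a\le10t . \]
We make it into a quad by taking as its ends
\[ \partial R\cap\{x\le x_0-t/50\}\qquad\text{and}\qquad\partial R\cap\{x\ge x_0+t/50\}. \]
Following \cite{KT}, we call a path in $\Sc$ that crosses this quad a \emph{bridge}. The lateral sides of the quad are the central segments, of length $t/25$, of the top and bottom of $R$.

Let $\Ring(t)$ be the event that $\Sc$ contains a circuit in $[-26t,26t]^2$ surrounding $(-14t,14t)^2$. The next lemma uses standard gluing constructions; compare \cite[Lemma 1]{KT}.

\begin{lemma}[Bridges give circuits]\label{l:glue}
For every $q>0$ there is a $\psi(q)>0$, depending only on $q$ and $\alpha$, such that if some $t$-admissible rectangle has a bridge with probability at least $q$, then $\P(\Ring(t))\ge\psi(q)$.
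\end{lemma}

\begin{proof}
It is enough to bound from below the probability that $H=[-30t,30t]\times[-5t,5t]$ is crossed horizontally. Indeed, Lemma \ref{l:move}(1) then gives the same bound for lengthwise crossings of $[-26t,26t]\times[14t,26t]$ and of its images under the powers of $\vartheta$, and these four crossings imply $\Ring(t)$.

By translation we may take $x_0=0$. Put $b=t/50$. A bridge either joins the two vertical sides of $R$, or has an endpoint in one of the four segments $(\pm[b,a])\times\{y_i\}$. One of these five events has probability at least $q/5$.

Suppose that it is the first. Let $R_j=R+(jt/20,0)$ for $|j|\le600$. Each $R_j$ is crossed horizontally with probability at least $q/5$. By Lemma \ref{l:move}(2), each $R_j\cap R_{j+1}$ is crossed vertically with probability at least $1/2$. If all these crossings occur, then $H$ is crossed horizontally.

The other four cases are alike, so suppose that with probability at least $q/5$ some bridge ends in $J_+=[b,a]\times\{y_1\}$. By reflection, the same holds for $J_-=[-a,-b]\times\{y_1\}$. Assume that both events occur. Either one of the two bridges joins $J_-$ to $J_+$, or their endpoints alternate along $\partial R$, in which case they intersect. In both situations $\Sc\cap R$ contains a path from $J_-$ to $J_+$, which we call an arch. So an arch exists with probability at least $(q/5)^{2/\alpha}$.

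Now assume that the translates of this event by $(jb,0)$ occur for all $|j|\le1500$. The feet of the $j$-th arch have abscissae $u_j\le(j-1)b$ and $v_j\ge(j+1)b$, so the intervals $(u_j,v_j)$ cover $[-30t,30t]$. Take a minimal subcover, ordered from left to right. Consecutive intervals $(u,v)$ and $(u',v')$ in it satisfy $u<u'<v<v'$. The corresponding arches lie on the same side of the line $y=y_1$, and so they intersect. The union of the selected arches therefore contains a horizontal crossing of $H$.

In each case we have intersected a bounded number of connection events, so \eqref{e:wfkg} gives the required bound.
\end{proof}

\subsection{The cascading argument}

Put $p=\frac12\cdot16^{-1/\alpha}\le\frac1{32}$. Call a scale $t$ \emph{good} if some $t$-admissible rectangle has a bridge with probability at least $p$, and \emph{bad} otherwise. The idea, taken from \cite{KT}, is that over a range of bad scales paths are forced through one small ball, with a probability that does not deteriorate from one scale to the next.

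Define
\[ \Lambda_t=[-1.1t,1.1t]\times[-t,t],\qquad Z_t=[-t/50,t/50]\times\{-t\}, \]
and note that $\Lambda_t$ is $t$-admissible. Let $T(t)$ be the event that a path in $\Sc\cap\Lambda_t$ joins $Z_t$ to the left or right side of $\Lambda_t$.

\begin{lemma}[Paths rarely turn on bad scales]\label{l:turn}
If $t$ is bad, then $\P(T(t))\le2p$.
\end{lemma}

\begin{proof}
Take a path in $\Sc\cap\Lambda_t$ from the left side to $Z_t$, and stop it if it reaches the line $x=t$. The rectangle $[-1.1t,t]\times[-t,t]$ is $t$-admissible with $x_0=-t/20$, and its right end contains $Z_t$. So the stopped path is a bridge of this rectangle, an event of probability less than $p$. The right side is handled by reflection.
\end{proof}

Fix $m>0$ and let $O=B(0,8m)$. We introduce two more connection events:
\begin{itemize}
\item $U(t)$: some path in $(\Sc\cap\Lambda_t)\setminus O$ joins $Z_t$ to the top of $\Lambda_t$;
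\item $W(t)$: there are paths in $\Sc\cap\Lambda_t$ from $O$ to the left side of $\Lambda_t$ and from $O$ to its right side.
\end{itemize}

\begin{lemma}[Passing to the next scale]\label{l:casc}
Let $4m\le t\le s/4$, and suppose that $t$ and $4t$ are bad. If $\P(U(t))\le1/8$, then $\P(W(4t))\ge1/2$ and $\P(U(4t))\le1/8$.
\end{lemma}

\begin{proof}
The rectangle $V=[-3.1t,3.1t]\times[-t,5t]$ is $t$-admissible. By self-duality, with probability at least $1-p$ there is a path in $\Sc\cap V$ from $Z_t$ to the top of $V$. Follow it from $Z_t$ until it first reaches the left side, the right side or the top of $\Lambda_t$. Outside $T(t)$, it reaches the top. Outside $U(t)$ as well, it must have met $O$. So, with probability at least $1-3p-1/8\ge3/4$, a path in $\Sc\cap V$ joins $O$ to the line $y=5t$.

Apply the symmetry $g_{0,1}$, which preserves $O$. By \eqref{e:approx}, the image of such a path stays in $\{x\le1.1t,\ |y|\le3.2t\}$ and reaches $\{x\le-4.9t\}$. It starts in $O$, and $O\subseteq[-2t,2t]^2$. Since $\Lambda_{4t}=[-4.4t,4.4t]\times[-4t,4t]$, the image contains a path in $\Lambda_{4t}$ from $O$ to the left side. Hence $\Sc$ contains such a path with probability at least $3/4$. By reflection the same is true for the right side, and so $\P(W(4t))\ge1/2$.

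Next we claim that $U(4t)\cap W(4t)\subseteq T(4t)$. The two paths given by $W(4t)$, joined by an arbitrary path in $O$, form a horizontal crossing of $\Lambda_{4t}$. The path given by $U(4t)$ meets this crossing, and it avoids $O$. It therefore meets one of the two paths given by $W(4t)$, which proves the claim. By \eqref{e:wfkg} and Lemma \ref{l:turn},
\[ \big(\tfrac12\P(U(4t))\big)^{1/\alpha}\le\P(T(4t))\le2p=16^{-1/\alpha}, \]
that is, $\P(U(4t))\le1/8$.
\end{proof}

\subsection{Concluding the proof of Theorem \ref{t:rsw}}

Since $\Sc$ is open, $\P(\Lambda_t\subseteq\Sc)\to\P(0\in\Sc)\ge1/2$ as $t\to0$. So all sufficiently small scales are good. Let $k\ge0$ be the least integer for which $m=4^{-k}s$ is good. By Lemma \ref{l:glue}, $\P(\Ring(m))\ge\psi(p)$.

For any $t\in[s/16,s]$, the circuit given by $\Ring(t)$ lies in $B(0,40s)$ and surrounds $B(0,s/2)$. This settles the case $k\le2$.

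Suppose that $k\ge3$, so that the scales $4m,16m,\dots,s$ are bad. The event $U(4m)$ is empty, because $\Lambda_{4m}\subseteq O$. Applying Lemma \ref{l:casc} successively with $t=4m,16m,\dots,s/4$ gives $\P(W(s))\ge1/2$. Since $26m<s$, the circuit given by $\Ring(m)$ lies in $\Lambda_s$ and separates $O$ from the sides of $\Lambda_s$. It therefore meets both paths given by $W(s)$, and on $W(s)\cap\Ring(m)$ the rectangle $\Lambda_s$ has a bridge. By \eqref{e:wfkg} this happens with probability at least $q=(\psi(p)/2)^{1/\alpha}$. Lemma \ref{l:glue} now gives $\P(\Ring(s))\ge\psi(q)$, a bound that depends only on $\alpha$. \qed

\section{Gaussian inequalities and variance estimates}\label{s:aux}

\subsection{Proof of Proposition \ref{p:holder}}

We prove the first statement. The second follows by reversing every inequality that comes from \eqref{e:cone}.

Choose finite sets $\mathcal P_i\subseteq D_i$, and let $\mathbf f$ be the Gaussian vector with blocks $f|_{\mathcal P_1},\dots,f|_{\mathcal P_k}$, which may be degenerate. Let $u_i$ be a smooth function of the $i$-th block that is bounded, is bounded away from zero, and has bounded derivatives. Assume that $u_i>0$ and that $\epsilon_iu_i$ is non-decreasing in each coordinate. We claim that
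\begin{equation}\label{e:smooth}
\E\Big[\prod_iu_i(\mathbf f)^q\Big]\ge\prod_i\E[u_i(\mathbf f)]^q .
\end{equation}

Let $(\beta_t)_{0\le t\le1}$ be a Brownian motion such that $\beta_1$ has the law of $\mathbf f$. Put
\[ v_i(t,z)=\E[u_i(z+\beta_1-\beta_t)],\qquad H^i_t=v_i(t,\beta_t),\qquad\lambda^i_t=\nabla\log v_i(t,\beta_t). \]
Then $H^i$ is a martingale, and $dH^i_t=H^i_t\langle\lambda^i_t,d\beta_t\rangle$. The vector $\lambda^i_t$ is supported on the $i$-th block, and by monotonicity $\epsilon_i\lambda^i_t$ has non-negative entries. We may thus regard $\epsilon_i\lambda^i_t$ as an element of $\Mc(D_i)$. By It\^o's formula, the process $\Pi_t=\prod_i(H^i_t)^q$ satisfies
\[ \frac{d\Pi_t}{\Pi_t}=q\Big\langle\sum_i\lambda^i_t,d\beta_t\Big\rangle
+\frac q2\Big(q\,\sigma^2\Big(\sum_i\lambda^i_t\Big)-\sum_i\sigma^2(\lambda^i_t)\Big)dt . \]
All coefficients are bounded, and the drift is non-negative by \eqref{e:cone}. Hence $\E[\Pi_1]\ge\Pi_0$, which is \eqref{e:smooth}.

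We pass to events by three approximations, each justified by bounded convergence. First, by mollifying and adding a small constant, \eqref{e:smooth} extends to monotone Lipschitz functions $u_i$ with values in $[0,1]$.

Second, it extends to monotone Lipschitz functions $u_i:C(D_i)\to[0,1]$. To see this, replace $f|_{D_i}$ by $\sum_{x\in\mathcal P_i}f(x)\phi_x$, where $(\phi_x)$ is a continuous partition of unity on $D_i$ with $\phi_x$ supported in $B(x,\delta)$. This interpolant is an increasing Lipschitz function of $f|_{\mathcal P_i}$, and it converges uniformly to $f|_{D_i}$ as $\delta\to0$.

Third, take $u_i=\min(1,j\operatorname{dist}(\cdot,A_i^c))$ if $A_i$ is open, and $u_i=\max(0,1-j\operatorname{dist}(\cdot,A_i))$ if $A_i$ is closed. These functions have the same monotonicity as $A_i$, and they converge pointwise to its indicator as $j\to\infty$. \qed

\subsection{Proof of Lemma \ref{l:ker}}

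Take a maximal set $\{z_i\}\subset\Xb$ of points at mutual distance at least $r/2$, and partition $\Xb$ into cells $V_i\subseteq B(z_i,r/2)$. Put $m_i=|\lambda|(V_i)$. The cells have diameter at most $r$, so $\sum_im_i^2\le I_r(\lambda)$. If $\Xb$ is compact and $r\le1$ there are at most $Cr^{-2}$ cells, and (1) follows from the Cauchy--Schwarz inequality.

Let $v\ge0$, and let $a_{ij}$ be the supremum of $(1+d/r)^{-2-\eta}\mathbf 1_{\{d\ge vr\}}$ over $V_i\times V_j$. A ball of radius $ur$ contains at most $C(1+u)^2$ of the points $z_j$. Summing over dyadic shells gives $\sum_ja_{ij}\le C_\eta(1+v)^{-\eta}$. Since $m_im_j\le(m_i^2+m_j^2)/2$, we obtain
\begin{equation}\label{e:tail}
\iint_{\{d\ge vr\}}|K|\,d|\lambda|\,d|\lambda|\le M\sum_{i,j}a_{ij}m_im_j\le C_\eta M(1+v)^{-\eta}I_r(\lambda).
\end{equation}
The case $v=0$ is (2).

If $v\ge2$ and $\lambda=\lambda^+-\lambda^-$ is $vr$-split, then $I_r(\lambda)=I_r(\lambda^+)+I_r(\lambda^-)$, and the cross terms in $K[\lambda]$ are bounded by \eqref{e:tail}. Hence $K[\lambda]\ge(b-C_\eta M(1+v)^{-\eta})I_r(\lambda)$, and (3) follows on taking $v$ large. \qed

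\subsection{Proof of Proposition \ref{p:band}}

The kernel of $E_L$ decays too slowly for Lemma \ref{l:ker}, so we compare $E_L$ from above and below with kernels to which that lemma applies.

For the upper bound, let $h$ be the heat kernel of $\Xb$ at time $L^{-2}$. Its multipliers are positive, and they are at least $e^{-2}$ at frequencies up to $L$. So $E_L(\lambda)\le Ch[\lambda]$. The standard Gaussian bound $h\le CL^2e^{-L^2d^2/5}$ (see \cite{LY}) and Lemma \ref{l:ker}(2), with $r=1/L$, give $h[\lambda]\le CL^2I_{1/L}(\lambda)$.

For the lower bound we use an invariant kernel $K$ that has no frequencies above $L$ and satisfies
\begin{equation}\label{e:jack}
c\,\mathbf 1_{\{d\le1/L\}}\le K\le C(1+Ld)^{-4}.
\end{equation}
On the sphere take the Jackson kernel
\[ K=\Big(\frac{\sin(kd/2)}{k\sin(d/2)}\Big)^4,\qquad k=\lfloor L/2\rfloor+1, \]
which is a polynomial in $\cos d$ of degree $2(k-1)\le L$. Here \eqref{e:jack} follows from the inequalities $|\sin ku|\le k|\sin u|$ and $2u/\pi\le\sin u\le u$ on $[0,\pi/2]$. On the plane take $K(x,y)=\hat\chi(L(x-y))^2$, where $\chi$ is a smooth radial probability density supported in $B(0,1/2)$. Then $\hat\chi$ is a real Schwartz function, and $\hat\chi\ge\cos(1/2)$ on the unit ball. On the torus take the periodisation of the planar kernel, which still satisfies \eqref{e:jack} because $L\ge1$.

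The multipliers of $K$ vanish above frequency $L$, and they are bounded in absolute value by $\int K(0,y)\,dy\le CL^{-2}$. Hence $K[\lambda]\le CL^{-2}E_L(\lambda)$ for every $\lambda$. On the other hand, \eqref{e:jack} gives $K[\mu]\ge cI_{1/L}(\mu)$ for non-negative $\mu$. By Lemma \ref{l:ker}(3) there is an absolute $C_1\ge2$ such that $K[\lambda]\ge\frac c2I_{1/L}(\lambda)$ for every $(C_1/L)$-split $\lambda$. The two bounds on $K[\lambda]$ together give the result. \qed

\end{document}
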